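\documentclass[12pt]{amsproc}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\wt}{wt}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\mul}[2]{\langle #1,#2\rangle}
\newcommand{\FF}{\mathbf F}
\newcommand{\OO}{\mathcal O}

\title{Invariant Vectors in Weyl Modules and Foulkes' Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  Symmetric group invariants in the balanced weight spaces of Weyl modules are compared.
  It is shown that there is an absolute constant $C$ such that $\Sym^a(\Sym^bV)$ embeds equivariantly in $\Sym^b(\Sym^aV)$ for every $V$ whenever $b\geq Ca$.
  Thus Foulkes' conjecture holds in a linear range.
  For all $b\geq a$, the conjecture is proved for partitions with at most $b-a+2$ boxes below the second row.
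  A straightening law for multisymmetric power sums is obtained.
  Invariant vectors are constructed from rigid configurations of points over finite fields.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $K$ is an algebraically closed field of characteristic zero, and $W_\lambda$ is the Weyl functor of a partition $\lambda$.
When $|\lambda|=nd$, the permutation matrices $S_n\subset GL_n(K)$ preserve the weight space of $W_\lambda(K^n)$ of weight $(d,\dotsc,d)$.
\begin{definition}
  The dimension of the space of $S_n$-invariant vectors in this weight space is denoted by $m_\lambda(n,d)$.
\end{definition}
This number is also the multiplicity of $W_\lambda$ in $\Sym^n\circ\Sym^d$ \cite{gay,howe}.
It is therefore a meeting point of plethysm and the problem of restriction from $GL_n(K)$ to $S_n$ (see Harman \cite{harman}).

Narayanan, Paul, Prasad and Srivastava \cite[Theorem~4.4]{npps} showed that $\dim W_\lambda(K^n)^{S_n}$ increases weakly with $n$.
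A comparison of the same kind for the balanced weight spaces was conjectured by Foulkes \cite{foulkes} in 1950: if $a\leq b$, then
\begin{equation}
  \label{eq:foulkes}
  m_\lambda(a,b)\leq m_\lambda(b,a)\quad\text{for every partition $\lambda$ of $ab$.}
\end{equation}
For partitions with two rows, equality holds by Hermite reciprocity.
The inequality is also known when the first row of $\lambda$ is very long \cite{manivel,bp}.
The conjecture has been proved for $a=2$ \cite{thrall}, $a=3$ \cite{ds}, $a=4$ \cite{mckay,mn} and $a=5$ \cite{cim}, and for $a=6$ in a recent preprint \cite{oai6}.
Brion \cite{brion} proved it when $b$ is sufficiently large in terms of $a$.
A recent preprint of OpenAI \cite{oaiq} reaches the range $b\geq a(a-1)$.

In this article the quadratic bound is replaced by a linear one.
\begin{theorem}
  \label{theorem:main}
  There is an absolute constant $C$ such that \eqref{eq:foulkes} holds whenever $b\geq Ca$.
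\end{theorem}
The constant is effective but very large, and we do not settle the range $a<b<Ca$.

Write $\bar\lambda=(\lambda_2,\lambda_3,\dotsc)$, and set
\begin{displaymath}
  \nu=(\lambda_3,\lambda_4,\dotsc),\qquad D=|\bar\lambda|,\qquad s=|\nu|.
\end{displaymath}
The method depends on $D$ and $s$.
When $s\leq b-a+2$, the Foulkes--Howe map is injective on the isotypic component of $\lambda$ (Theorem~\ref{theorem:howe}).
When $s$ is larger and $D$ is small, both sides of \eqref{eq:foulkes} are compared with a polynomial ring of power sums (Theorems~\ref{theorem:small} and~\ref{theorem:middle}).
The key step there is a straightening law (Lemma~\ref{lemma:straight}).
In the remaining cases we construct more invariant vectors than the left hand side of \eqref{eq:foulkes} can have (Theorems~\ref{theorem:tworows} and~\ref{theorem:large}).
The cases are assembled in Section~\ref{sec:proof}.

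For symmetric functions we follow \cite{macdonald}.
We write $f\leq g$ when $g-f$ is Schur-positive, and $\mul M\kappa$ for the multiplicity of $W_\kappa$ in a module or character $M$.
The Kostka numbers $K_{\kappa\gamma}$ decrease as $\gamma$ goes up in the dominance order.
Hence, for compositions $\delta$ and $\epsilon$ of the same integer $M$,
\begin{equation}
  \label{eq:dom}
  h_\delta\leq h_\epsilon\quad\text{if $\delta$ has at most $r$ parts and every $\epsilon_i\leq M/r$.}
\end{equation}
We always assume that $\lambda$ has at most $a$ parts, since otherwise $m_\lambda(a,b)=0$.
In Sections~\ref{sec:power} and~\ref{sec:rigid}, $C_0$ is a sufficiently large absolute constant, $a$ is sufficiently large, and all implied constants are absolute.

\section{The Foulkes--Howe Map}
\label{sec:howe}
Let $\dim V\geq\max(a,2)$.
If $T$ is a form of degree $a$ on $\Sym^bV$, then $T(\ell_1\dotsb\ell_b)$ is a symmetric function of $\ell_1,\dotsc,\ell_b\in V$ of degree $a$ in each.
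This defines the Foulkes--Howe map (see \cite{howe,rsw})
\begin{displaymath}
  \Psi:\Sym^a(\Sym^bV^*)\to\Sym^b(\Sym^aV^*).
\end{displaymath}
It is not injective for $a=b=5$ \cite{mn}.

\subsection{Few Boxes Below the Second Row}
\begin{theorem}
  \label{theorem:howe}
  If $s\leq b-a+2$, then $\Psi$ is injective on the isotypic component of $W_\lambda(V^*)$.
  In particular, $m_\lambda(a,b)\leq m_\lambda(b,a)$.
\end{theorem}
The proof rests on a lemma about binary forms.
The cohomological step in the lemma is the vanishing theorem for Koszul modules of Aprodu, Farkas, Papadima, Raicu and Weyman \cite{afprw}, in the case that we need.
\begin{lemma}
  \label{lemma:pencil}
  Let $\dim E=2$ and $m\geq2$.
  Let $\Omega(h,g)$ be a polynomial on $\Sym^mE\times\Sym^{m-2}E$ which is linear in $g$ and homogeneous of degree $r<m$ in $h$.
  If $\Omega(\ell^2g,g)=0$ for all $\ell\in E$ and all $g$, then $\Omega=0$.
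\end{lemma}
\begin{proof}
  We work on the projective space $\mathbf P^m$ of forms $h$, with tangent bundle $\mathcal T$.
  The Jacobian map $k\mapsto\{h,k\}$ on $\Sym^mE$ has kernel $Kh$.
  It gives an exact sequence of vector bundles
  \begin{displaymath}
    0\to\mathcal T(-2)\to\Sym^{2m-2}E\otimes\OO\to\mathcal F\to0,
  \end{displaymath}
  where $\mathcal F$ has rank $m-1$ and determinant $\OO(m-1)$.

  Multiplication by $h$ gives $\mu:\Sym^{m-2}E\otimes\OO(-1)\to\mathcal F$, and $\det\mu$ has degree $2m-2$.
  If $h$ is square-free and $hg=\{h,k\}$, then $h$ divides $k$, so $g=0$.
  If $h=\ell^2g$ and $\ell,\ell'$ is a basis of $E$, then $hg$ is proportional to $\{h,\ell\ell'g\}$.
  So $\det\mu$ is a non-zero multiple of the discriminant, which is irreducible of the same degree.
  At a general point $\ell^2g$ of the discriminant, $\det\mu$ therefore vanishes simply, and $\ker\mu=Kg$.
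  Since $\Omega$ kills this kernel, $\Omega\circ\mu^{-1}$ has no pole.
  It is a global section of
  \begin{displaymath}
    \mathcal F^*(r-1)=(\wedge^{m-2}\mathcal F)(r-m).
  \end{displaymath}
  This bundle has a resolution whose $i$th term, for $0\leq i\leq m-2$, is a sum of copies of $\Sym^i(\mathcal T(-2))(r-m)$.
  The $i$th term has $H^i=0$.
  For $i=0$ this is because $r<m$.
  For $1\leq i\leq m-2$ it follows from the Euler sequence, which resolves the term by two sums of line bundles.
  Hence there is no non-zero global section.
\end{proof}
\begin{proof}
  [Proof of Theorem~\ref{theorem:howe}]
  Write $V=E\oplus E'$ with $\dim E=2$.
  Scaling $E'$ defines a grading on polynomial functions, which we call the \emph{level}.
  The module $W_\lambda(V^*)$ has a vector of level $s$.
  So if the theorem fails, some non-zero form $T$ of degree $a'\leq a$ and level $s'\leq b-a+2$ vanishes on all products.
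  Choose it with $a'$ minimal, and then with $s'$ minimal.

  Let $G$ be the group of maps $e+e'\mapsto e+e'+\phi(e)$, where $\phi:E\to E'$ is linear.
  An element of $G$ changes $T$ by terms of lower level, so $T$ is $G$-invariant.
  For $z\in V$ and $1\leq d\leq b$ put
  \begin{displaymath}
    \eta_d=\mathrm dT_{\ell_1\dotsb\ell_b}(z^d\ell_{d+1}\dotsb\ell_b).
  \end{displaymath}
  We have $\eta_1=0$, and $\eta_b\neq0$ by the minimality of $a'$.
  Take the least $d\geq2$ with $\eta_d\neq0$.
  The derivatives of $\eta_d$ with respect to $z$ in the directions $\ell_1$ and $\ell_2$ vanish.
  Putting $\ell_2=\ell_1+\varepsilon u$ and letting $\varepsilon\to0$ shows that $\eta_d$ is constant in $z$ when $\ell_1=\ell_2$.
  Thus
  \begin{equation}
    \label{eq:diag}
    \eta_d=0\quad\text{whenever }\ell_1=\ell_2.
  \end{equation}

  By $G$-invariance, $\eta_d$ remains non-zero when $\ell_1,\ell_2$ are restricted to $E$.
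  It then depends only on the $E'$-component of $z$, so it has level $s'-d$ in $\ell_3,\dotsc,\ell_b$.
  Any one of its monomials avoids the $E'$-coordinates of at least $b-s'$ of $\ell_{d+1},\dotsc,\ell_b$.
  Let $S$ consist of these indices together with $1$ and $2$, so that $m:=|S|\geq a$.
  Fix $z$ and the $\ell_k$ with $k\notin S$ in such a way that $\eta_d$ is a non-zero function of $(\ell_k)_{k\in S}\in E^m$.
  Define
  \begin{displaymath}
    \Omega(h,g)=\mathrm dT_{hQ}(z^dgQ'),\qquad Q=\prod_{k\notin S}\ell_k,\quad Q'=\prod_{k\notin S,\;k>d}\ell_k.
  \end{displaymath}
  Then $\Omega\neq0$, it has degree $a'-1<m$ in $h$, and $\Omega(\ell^2g,g)=0$ by \eqref{eq:diag}.
  This contradicts Lemma~\ref{lemma:pencil}.
\end{proof}

\subsection{The Quadratic Range}
The next statement is a slightly weaker form of the theorem of \cite{oaiq}.
We include a proof for completeness and claim no novelty for it.
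The use of polarization operators goes back to McKay \cite{mckay}.
\begin{theorem}
  \label{theorem:quadratic}
  If $b\geq a^2$, then $\Psi$ is injective.
\end{theorem}
\begin{proof}
  By the representation theory of $\mathfrak{sl}_2$, the operator $y\partial_x$ is injective on polynomials in $x,y\in V$ of bidegree $(i,j)$ with $i>j$.
  We use induction on $a$, the case $a=1$ being clear.
  Regard $T\in\ker\Psi$ as a symmetric multilinear form, and let $Q=\ell_1\dotsb\ell_{b-a}$.
  Binary forms in $x,t\in V$ are products, so $T(x^aQ,t^aQ,\dotsc,t^aQ)=0$.
  Up to a scalar, this expression is obtained from $T(x^b,t^aQ,\dotsc,t^aQ)$ by the operators $\ell_i\partial_x$.
  Each is applied injectively, so the latter expression vanishes too.
  By induction, $T(x^b,t^ax_2^{b-a},\dotsc,t^ax_a^{b-a})=0$.
  This is obtained from $T(x^b,x_2^b,\dotsc,x_a^b)$ by the operators $t\partial_{x_i}$, which are applied injectively because $b-a\geq a(a-1)$.
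  So $T=0$.
\end{proof}

\section{Seminvariants and Power Sums}
\label{sec:power}
\subsection{Two Bounds}
Let $V=Kt\oplus U$ with $\dim U=a$.
Let $P$ be the symmetric algebra of $\bigoplus_{j=2}^a\Sym^jU$.
The generator corresponding to $g\in\Sym^jU$ is written $q(g)$, and has \emph{size} $j$.
Let $P^N$ be the span of the products of at most $N$ generators.
The products whose sizes form the partition $\beta=2^{b_2}3^{b_3}\dotsb$ span a module with character
\begin{displaymath}
  h^\beta=\prod_jh_{b_j}[h_j].
\end{displaymath}

Let $A=(\Sym(U)^{\otimes a})^{S_a}$ be the ring of multisymmetric polynomials.
We call its tensor factors \emph{slots}.
Let $[g_1,\dotsc,g_m]\in A$ be the sum over all ways of placing $g_1,\dotsc,g_m\in\Sym(U)$ in distinct slots.
The power sums are $p(g)=[g]$, and inclusion--exclusion gives
\begin{equation}
  \label{eq:frob}
  [g_1,\dotsc,g_m]=\sum_{w\in S_m}\sgn(w)\prod_{\text{cycles $c$ of $w$}}p\Big(\prod_{i\in c}g_i\Big).
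\end{equation}
So $A$ is spanned by products of at most $a$ power sums.
Let $\bar A$ be the quotient of $A$ by the $p(u)$, $u\in U$.
Define $\pi:P\to\bar A$ by $q(g)\mapsto p(g)$.
Since $p(u^e)$ is a polynomial in $p(u),\dotsc,p(u^a)$, a power sum of size $e$ lies in $\pi(P^e)$.
\begin{lemma}
  \label{lemma:bounds}
  We have $m_\lambda(a,b)\leq\mul{\bar A}{\bar\lambda}$.
  If $b\geq3N$, then $\mul{P^N}{\bar\lambda}\leq m_\lambda(b,a)$.
\end{lemma}
\begin{proof}
  Call a vector a seminvariant if it is fixed by all the translations $u\mapsto u+\xi(u)t$, $\xi\in U^*$.
  The seminvariants of $W_\lambda(V)$ form a copy of $W_{\bar\lambda}(U)$.
  Setting $t=1$ embeds the seminvariants of $\Sym^a(\Sym^bV)$ in the translation invariants of $A$.
  The latter map isomorphically onto $\bar A$, which proves the first bound.

  For the second we use a version of the classical protomorphs.
  Write $f(g)$ for the generator $t^{a-j}g$ of $\Sym(\Sym^aV)$, where $g\in\Sym^jU$.
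  For $2\leq j\leq a$, send $q(u^j)$ to the image in $\Sym^3(\Sym^aV)$ of
  \begin{displaymath}
    t_1^at_2^at_3^a(2u_1/t_1-u_2/t_2-u_3/t_3)^j\in(\Sym^aV)^{\otimes3}.
  \end{displaymath}
  This is a seminvariant.
  It equals $(2^j+2(-1)^j)f(1)^2f(u^j)$ plus a polynomial in the $f(g)$ with $\deg g<j$.
  So $f(1)$ and the images of a basis of generators are algebraically independent.
  Multiplying by suitable powers of $f(1)$ embeds $P^N$ in the seminvariants of degree $b$.
\end{proof}

\subsection{Few Boxes Below the First Row}
\begin{theorem}
  \label{theorem:small}
  If $\lambda_3\geq2$ and $D\leq a^{1.99}$, then $\mul{\bar A}{\bar\lambda}\leq\mul{P^{20a}}{\bar\lambda}$.
\end{theorem}
We shall show that $\bar\lambda$ occurs at least as often in the kernel of $\pi:P^{20a}\to\bar A$ as in its cokernel.
Two lemmas are needed.
\begin{lemma}
  \label{lemma:kernel}
  The character of this kernel is at least $s_{(a,2)}\sum_\beta h^\beta$, where $\beta$ runs over partitions with at most $2a$ parts, all in $[2,a/3]$.
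\end{lemma}
\begin{proof}
  For $g\in\Sym^2U$, the element $[g,u,\dotsc,u]$ with $a$ copies of $u$ is zero.
  Expand it formally by \eqref{eq:frob}, discard the terms with a factor of size one, and restrict to $W_{(a,2)}(U)\subset\Sym^2U\otimes\Sym^aU$.
  The term of size $a+2$ vanishes on this submodule.
  We get an equivariant map $\psi:W_{(a,2)}(U)\to P^a\cap\ker\pi$.

  Write the highest weight vector as $(x_1y_2-y_1x_2)^2x_2^{a-2}$.
  Consider the permutations with two cycles in which the cycle of $g$ has $k$ other entries.
  They contribute the image in $P$ of
  \begin{displaymath}
    (-1)^{a-1}k!\,(a-k-1)!\binom{a-2}k(x_1y_2-y_1x_2)^2x_1^kx_2^{a-2-k}.
  \end{displaymath}
  The contributions of $k$ and $a-2-k$ have the same sign.
  Taking $k=\lfloor a/2\rfloor-1$, we see that $\psi$ has a non-zero component involving only generators of size greater than $a/3$.
  Therefore multiplication is injective on the tensor product of the image of $\psi$ with the ring generated in sizes at most $a/3$.
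\end{proof}
Let $\partial$ be the adjoint of multiplication by $h_1$.
It is a derivation, and $\partial(h_m[h_j])=h_{j-1}\cdot h_{m-1}[h_j]$.
\begin{lemma}
  \label{lemma:borrow}
  If $f\geq0$ and $\kappa_2\geq2$, then $\mul{h_af}\kappa\leq\mul{s_{(a,2)}\partial^2f}\kappa$.
\end{lemma}
\begin{proof}
  We may assume that $\kappa_1\geq a$.
  By adjunction, it is enough to show that $s_{\kappa/(a)}\leq h_1^2s_{\kappa/(a,2)}$.
  The coefficient of $s_\mu$ in a skew Schur function is the rank of the Young symmetrizer of the diagram on the Specht module of $\mu$ \cite{jp}.
  Detaching two boxes shrinks the row and column groups.
  So the old symmetrizer is a two-sided multiple of the new one, and its rank is no larger.
\end{proof}
\begin{proof}
  [Proof of Theorem~\ref{theorem:small}]
  In degree $D$, the character of the cokernel is at most $\sum h^\alpha$.
  Here $\alpha\vdash D$ has at most $a$ parts, none equal to $1$, and its parts greater than $a$ add up to more than $19a$.
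  Let $\alpha_1,\dotsc,\alpha_l$ be the parts greater than $a/4$, and let $\alpha^\circ$ consist of the others.
  Then $h^\alpha\leq h_af$, where $f=h_{\alpha_1-a}h_{\alpha_2}\dotsb h_{\alpha_l}h^{\alpha^\circ}$.

  Now $\partial^2f$ is a sum of at most $a^2$ terms $h_\delta h^\gamma$, where $\gamma$ is $\alpha^\circ$ with at most two parts deleted.
  Put $M=|\delta|=D-a-2-|\gamma|$, so that $M\geq17a$.
  Both $\delta$ and $\alpha\setminus\gamma$ have at most $5M/a$ parts, and $\delta$ has a part greater than $a/2$.
  As $\alpha$ varies, a given $\gamma$ occurs in at most $a^{11M/a}$ terms.
  By the two lemmas, it suffices to bound the sum of all the terms by $\sum_\beta h^\beta$, with $\beta$ as in Lemma~\ref{lemma:kernel}.

  Let $L=\lceil a^{0.997}\rceil$.
  Enlarge $\gamma$ to a random partition $\beta$ of $|\gamma|+M$ as follows.
  While more than $a/3$ boxes remain to be added, add a part chosen uniformly from the sizes in $[L,2L)$ not yet present.
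  At most $D/L\leq L/2$ such sizes are ever present.
  Add what remains as a last part, which is the only part greater than $a/4$.
  Then $\beta$ has at most $2a$ parts.
  Splitting the last part off the largest part of $\delta$, and applying \eqref{eq:dom} to the rest, gives $h_\delta h^\gamma\leq h^\beta$.

  Average this inequality over the random choices, and sum over all terms.
  A sequence of $k$ choices has probability at most $(2/L)^k$.
  It forces $M\leq3Lk$, so $a^{11M/a}\leq2^k$.
  A given $\beta$ contains at most $(D/L)^k$ such sequences, and each determines $\gamma$.
  So the total coefficient of $h^\beta$ is at most $\sum_{k\geq1}(4D/L^2)^k<1$.
\end{proof}

\subsection{A Straightening Law}
\begin{theorem}
  \label{theorem:middle}
  If $D>a^{1.99}$ and $C_0\leq s/a\leq(a^2/D)^2$, then $\mul{\bar A}{\bar\lambda}\leq\mul{P^{7a}}{\bar\lambda}$.
\end{theorem}
Assume these hypotheses for the rest of this section, and put $L=\lceil\sqrt D\rceil$.
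Then $s\leq a^{1.02}$ and $\lambda_2\geq D/2$, and $L/a$ is small because $C_0$ is large.

Write $U=Kx\oplus U'$.
A \emph{type} is a multiset $\sigma$ of pairs $(i,j)\neq(0,0)$ of non-negative integers.
The \emph{size} of $(i,j)$ is $i+j$.
The sums of the first and second coordinates are $|\sigma|_1$ and $|\sigma|_2$.
If $(i,j)$ occurs $m_{ij}$ times, put
\begin{displaymath}
  H_\sigma=\prod_{i,j}h_{m_{ij}}[h_j].
\end{displaymath}
This is the $GL(U')$-character of the span of the elements $[g_1,\dotsc,g_m]$ (if $m\leq a$) having one entry in $x^i\Sym^jU'$ for each pair of $\sigma$.
The same is true of the corresponding products in $P$.
For a set $\mathcal S$ of types, let $\wt(\mathcal S)=\sum_{\sigma\in\mathcal S}\mul{H_\sigma}\nu$.
\begin{definition}
  A type is \emph{sparse} if fewer than $4L$ of its pairs have $j>0$.
  It is \emph{exceptional} if it is sparse or has a pair with $j>L$.
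  Let $\mathcal E$ be the set of exceptional types with at most $a$ pairs, $|\sigma|_1=\lambda_2$ and $|\sigma|_2=s$.
  Let $\mathcal G$ be the set of all types with at most $2a$ pairs, each of size at most $a/2$, such that $\lambda_2/20\leq|\sigma|_1\leq\lambda_2-20a$ and $|\sigma|_2=s$.
\end{definition}
Theorem~\ref{theorem:middle} follows by combining Lemmas~\ref{lemma:straight}, \ref{lemma:rare} and~\ref{lemma:lift} below.
\begin{lemma}
  [Straightening]
  \label{lemma:straight}
  $\mul{\bar A}{\bar\lambda}\leq\mul{P^{3a}}{\bar\lambda}+\wt(\mathcal E)$.
\end{lemma}
\begin{proof}
  Let $x_i$ denote $x$ in the $i$th slot.
  Let $R\subset A$ be the ring of symmetric polynomials in $x_1,\dotsc,x_a$, with power sums $p_j$ and elementary symmetric polynomials $e_j$.
  Put $n=a-3L$, and
  \begin{displaymath}
    \mathfrak a=(p_{L+1},\dotsc,p_a,\;e_{n+1},\dotsc,e_{n+L})\subset R.
  \end{displaymath}
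  Newton's identity $le_l=\sum_{i=1}^l\pm p_ie_{l-i}$ shows inductively that $e_l\in\mathfrak a$ for all $l>n$.
  The identity $p_j=\sum_{i=1}^a\pm e_ip_{j-i}$, valid for $j>a$, then shows that $p_j\in\mathfrak a$ for all $j>L$.
  By \eqref{eq:frob}, $R/\mathfrak a$ is therefore spanned by products of at most $a$ of $p_1,\dotsc,p_L$.
  Also, if $M$ is any set of $3L$ slots, the other $n$ variables have $e_l=0$ for $l>n$.
  This means that
  \begin{equation}
    \label{eq:reserve}
    \sum_{i=0}^l(-1)^ih_i(x_M)\,e_{l-i}=0\quad\text{for }l>n.
  \end{equation}

  Fix $m$ with $4L\leq m\leq a$.
  Consider products $x^cF$ of degree at most $D$, where $x^c=x_1^{c_1}\dotsb x_m^{c_m}$ and $F\in R$ is homogeneous.
  Call $x^c$ \emph{low} if every $c_i\leq a-L$.
  We claim that $x^cF$ is a combination of such products in which the monomial is low and $F$ is a product of at most $2a$ of $p_1,\dotsc,p_a$.
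  Since $D\leq L^2$, at least $3L$ of the $c_i$ are at most $L$.
  Call these slots \emph{spare}.

  If $c_i>a-L$, let $M$ consist of $i$ and $3L-1$ spare slots.
  Use \eqref{eq:reserve} with $l=n+1$ to rewrite $x_i^{n+1}$.
  This lowers $c_i$, and the other exponents in $M$ stay at most $L+n+1\leq a-L$.
  Repeating, we may assume that $x^c$ is low.

  For low $x^c$, we show by induction on $\deg F$ that $a+\deg F/L$ power sums suffice.
  By the description of $R/\mathfrak a$, only two cases need attention.
  If $F=p_jF'$ with $L<j\leq a$, apply the induction hypothesis to $F'$.
  If $F=e_lF'$ with $n<l\leq n+L$, rewrite $e_l$ by \eqref{eq:reserve}, with $M$ a set of spare slots.
  This lowers $\deg F$, and the monomials stay low because $L+l\leq a-L$.
  The claim follows.

  Now call a slot of a monomial \emph{marked} if it involves $U'$.
  Take an element $[g_1,g_2,\dotsc]$ of degree $D$ whose entries are monomials, and whose type is not exceptional.
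  It has $m\geq4L$ marked slots, carrying monomials $y_1,\dotsc,y_m\in\Sym(U')$ of degree at most $L$.
  A symmetric polynomial in $x_{m+1},\dotsc,x_a$ lies in $R[x_1,\dotsc,x_m]$.
  So the element is a combination of terms
  \begin{displaymath}
    [x^{c_1}y_1,\dotsc,x^{c_m}y_m]\,F,
  \end{displaymath}
  and these depend linearly on the polynomial $x^cF$.
  We may therefore take $x^cF$ as in the claim.
  Modulo elements with fewer marked slots, such a term equals $F\prod_ip(x^{c_i}y_i)$, whose image in $\bar A$ lies in $\pi(P^{3a})$.
  By induction on $m$, the degree $D$ part of $\bar A/\pi(P^{3a})$ is spanned by elements of exceptional type.
  Each copy of $W_{\bar\lambda}(U)$ in this quotient contributes a copy of $W_\nu(U')$, which proves the lemma.
\end{proof}

\subsection{The Exceptional Types}
\begin{lemma}
  \label{lemma:rare}
  $\wt(\mathcal E)\leq\exp(-a^{0.3})\wt(\mathcal G)$.
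\end{lemma}
\begin{proof}
  For $\sigma\in\mathcal E$ we choose $\sigma_0\subset\sigma$ and an integer $r$, writing $I=|\sigma_0|_1$ and $J=|\sigma_0|_2$.
  If $\sigma$ is sparse, let $\sigma_0=\sigma$ and $r=4L$.
  Otherwise let $\sigma_0$ consist of a pair with $j>L$, all pairs of size greater than $a/4$, and the $\lceil a^{0.2}\rceil$ pairs with the largest $i$.
  In this case let $r=\lceil\max(10I/a,4a^{0.2})\rceil$.
  Apart from pairs $(i,0)$ in the sparse case, $\sigma_0$ has at most $r$ pairs.
  In both cases
  \begin{displaymath}
    a^{1.18}\leq I\leq ra,\qquad J\geq L,\qquad a^{0.2}\leq r\leq5\sqrt D.
  \end{displaymath}
  Put $\rho=(a/r)^{1/4}$ and $\theta=r\rho$.
  Then $\rho$ is large with $C_0$, and $a^{0.4}\leq\theta\leq a$.
  Moreover
  \begin{equation}
    \label{eq:theta}
    \theta^3=r^2a/\rho\leq I^2J/D\leq J^3.
  \end{equation}
  Indeed, $I^2J/D\geq r^2a/200$ in the sparse case, and also when $r=\lceil10I/a\rceil$.
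  In the remaining case $\theta^3=O(a^{1.2})$, while $I^2J/D\geq a^{1.36}$.

  We count the possibilities for $\sigma_0$, given the case, $I$ and $J$.
  A multiset of $r$ first coordinates can be chosen in at most $(I+r^2)^r/r!^2$ ways, and the second coordinates in at most $\binom{J+r}r$ ways.
  In the sparse case, the pairs $(i,0)$ form a partition of a known integer at most $D$, which gives a further factor of at most $e^r$.
  Now $I/r^2\leq\rho^4$, and $J/r\leq(a^2/D)^2\rho^4=O(\rho^{20})$.
  So the count is $\rho^{O(r)}\leq e^{\theta/1000}$.

  Put $i_0=\lfloor250I/\theta\rfloor$, $j_0=\lceil1000J/\theta\rceil$, and $B=[i_0,2i_0)\times[j_0,2j_0)$.
  A type with $|\cdot|_1\leq D$ has at most $D/i_0$ pairs in $B$.
  By \eqref{eq:theta}, this is less than $10^{-7}|B|$.
  Replace $\sigma_0$ by random new pairs with second coordinates adding up to $J$, as follows.
  While at least $2j_0$ remains of $J$, add a pair chosen uniformly from those in $B$ not yet present.
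  Finally add $(\lceil a/3\rceil,j)$, where $j$ is what remains.
  Call the resulting type $\sigma'$.

  The number $k$ of random pairs lies between $\theta/3000$ and $\theta/1000$.
  Their first coordinates add up to between $I/13$ and $I/2$.
  Their sizes are at most $500a/\rho+a^{0.7}\leq a/4$.
  So $\sigma'\in\mathcal G$, and the last pair is its only pair of size greater than $a/4$.
  As $2j_0\leq J/r$, \eqref{eq:dom} gives $H_\sigma\leq H_{\sigma'}$.

  Average over the random choices and sum over $\sigma$.
  A sequence of $k$ choices has probability at most $(2/|B|)^k$.
  Given the case, $I$ and $J$, a type $\sigma'$ contains at most $(10^{-7}|B|)^k$ such sequences, and each determines $\sigma\setminus\sigma_0$.
  So the total coefficient of $H_{\sigma'}$ is a sum of at most $2a^4$ quantities, each bounded by
  \begin{displaymath}
    e^{\theta/1000}\sum_{k\geq\theta/3000}(2\cdot10^{-7})^k\leq e^{-\theta/300}.
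  \end{displaymath}
  Since $\theta\geq a^{0.4}$, the lemma follows.
\end{proof}
\begin{lemma}
  \label{lemma:lift}
  $\wt(\mathcal G)\leq a^4\big(\mul{P^{7a}}{\bar\lambda}-\mul{P^{3a}}{\bar\lambda}\big)$.
\end{lemma}
\begin{proof}
  If $\kappa_1\geq\mu_2$, then $s_{\mu/\kappa}=h_{\mu_1-\kappa_1}s_{\bar\mu/\bar\kappa}$.
  In that case
  \begin{equation}
    \label{eq:levi}
    \mul{s_\kappa h^\beta}\mu=\sum_\sigma\mul{s_{\bar\kappa}H_\sigma}{\bar\mu},
  \end{equation}
  the sum being over types with sizes $\beta$ and $|\sigma|_1=\mu_1-\kappa_1$.

  List the pairs of $\sigma\in\mathcal G$ in increasing order of size.
  The list contains more than $s/a$ disjoint runs with $|\cdot|_1\geq s$, so one of these has $|\cdot|_2\leq a$.
  Add $1$, $2$ or $3$ to the first coordinate of each pair, according as it comes before, in, or after this run.
  This does not decrease $H_\sigma$.
  The run now consists of all the pairs whose sizes lie in some interval.
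  The new type and this interval determine $\sigma$, and there are at most $a^2$ intervals.

  Fix the interval, the sizes $\beta^*$ inside it, the sizes $\beta^\circ$ outside it, and the value $n-a$ of $|\cdot|_1$ on the new type.
  Note that $n\leq\lambda_2-13a$.
  We have
  \begin{displaymath}
    \mul{h_ah^{\beta^*}h^{\beta^\circ}}{(n,\nu)}\geq\sum_{\kappa_1\geq s,\;|\bar\kappa|\leq a}\mul{h_ah^{\beta^*}}\kappa\,\mul{s_\kappa h^{\beta^\circ}}{(n,\nu)}.
  \end{displaymath}
  Formula \eqref{eq:levi} applies to both factors.
  It shows that the right hand side is at least the total weight of the new types with these data.
  The products $h_ah^{\beta^*}h^{\beta^\circ}$ are characters of distinct summands of $P^{3a}$.
  Hence
  \begin{displaymath}
    \wt(\mathcal G)\leq a^2\sum_{s\leq n\leq\lambda_2-13a}\mul{P^{3a}}{(n,\nu)}.
  \end{displaymath}
  For each of these at most $a^2$ values of $n$, choose a product of exactly $4a$ generators $q(x^e)$ of total size $\lambda_2-n$.
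  Multiplication by it embeds the highest weight vectors of weight $(n,\nu)$ in $P^{3a}$ among those of weight $\bar\lambda$ in $P^{7a}/P^{3a}$.
\end{proof}

\section{Invariant Vectors from Rigid Configurations}
\label{sec:rigid}
\subsection{Products of Minors}
Let $v=(v_1,\dotsc,v_N)$ be vectors with $a$ coordinates each.
We again call the indices slots.
For a list $I$ of $c\leq a$ slots, let $\Delta_I$ be the determinant of the first $c$ coordinates of $(v_i)_{i\in I}$.
For a partition $\mu$ with at most $a$ parts, let $R_\mu$ be the span of the products with one factor $\Delta_I$ for each column of $\mu$, with $|I|$ the length of that column.
Let $R_{\mu,\omega}$ be its part of multidegree $\omega$.
The products indexed by semistandard tableaux form a basis over every field \cite[Section~8.1]{fulton}.
Over $K$ we have $R_\mu\cong W_\mu(K^N)$, so
\begin{displaymath}
  m_\mu(N,a)=\dim(R_{\mu,(a^N)})^{S_N}.
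\end{displaymath}
Multiplying highest weight vectors in the domain $\Sym(\Sym^aV)$ gives
\begin{equation}
  \label{eq:semigroup}
  m_{\mu+\kappa}(N+N',a)\geq m_\mu(N,a)\quad\text{if }m_\kappa(N',a)>0.
\end{equation}
This applies to $\kappa=(a)$.
By Hermite reciprocity it also applies to $\kappa=(2a,2a)$, since the binary quartic has invariants of degrees $2$ and $3$.

We shall control sums over $S_N$ by means of factors that vanish at most rearrangements of a chosen point.
Tableaux designed for such a purpose appear in the work of Ikenmeyer and Kandasamy \cite{ik}.
Our factors come from finite fields.
Call a sequence of points of $\mathbf P^{r-1}$ \emph{framed} if any $r+1$ cyclically consecutive points are in general position.
\begin{lemma}
  \label{lemma:frame}
  Let $p$ be a prime, $k\geq r+2$, and let $z_1,\dotsc,z_k\in\FF_p^r$ be framed.
  There is an integer combination $\phi$ of products of $k(2p(r-1)+1)$ determinants of size $r$, of the same degree in each of its $k$ arguments, with the following properties.
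  We have $\phi(z)\neq0$.
  If $z'\in(\FF_p^r)^k$ and $\phi(z')\neq0$, then some projective transformation takes $z_i$ to $z_i'$ for all $i$.
\end{lemma}
\begin{proof}
  Read indices modulo $k$.
  Let $d_i$ be the determinant of the arguments $i,\dotsc,i+r-1$, and let $d_i(l,j)$ be the same determinant with $l$ replaced by $j$.
  For $i<l<i+r$ put
  \begin{align*}
    X_{il}&=d_i(l,i+r+1)\,d_i(i,i+r),\\
    Y_{il}&=d_i(l,i+r)\,d_i(i,i+r+1).
  \end{align*}
  Then $Y_{il}(z)\neq0$.
  Let $\alpha_{il}$ be an integer lifting $X_{il}(z)/Y_{il}(z)$, and take
  \begin{displaymath}
    \phi=\prod_id_i\prod_l\big(Y_{il}^p-Y_{il}(X_{il}-\alpha_{il}Y_{il})^{p-1}\big).
  \end{displaymath}
  Over $\FF_p$, this is non-zero exactly when all $d_i$ and $Y_{il}$ are non-zero and $X_{il}/Y_{il}=\alpha_{il}$.
  Any $r+1$ consecutive points then form a projective frame, in which the next point has prescribed coordinates.
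\end{proof}

\subsection{Two Long Rows}
\begin{theorem}
  \label{theorem:tworows}
  Suppose that $D>a^{1.99}$, that $b/2\leq s\leq a^{1.98}$, and that $s/a\geq\max(C_0,(a^2/D)^2)$.
  If $b\geq100a$, then $m_\lambda(a,b)\leq m_\lambda(b,a)$.
\end{theorem}
\begin{proof}
  Let $K^*$ be the largest Kostka number $K_{\nu\gamma}$ with $\gamma$ of length at most $a$.
  Write $V=Kt\oplus Kx\oplus U'$, and sort the monomials of $\Sym^a(\Sym^bV)$ by their multiset of exponents of $x$.
  This gives
  \begin{equation}
    \label{eq:upper}
    m_\lambda(a,b)\leq\binom{a+b}a\dim W_\nu(K^a)\leq\binom{a+b}a\binom{a+s}aK^*\leq(s/a)^{4a}K^*.
  \end{equation}

  Let $D_0=\min(D,a^2)$.
  Subtract copies of $(a)$ from $\lambda$, and copies of $(2a,2a)$ when that is impossible, until a partition $\mu$ of $aN$ with $100a\leq N\leq100a+3$ is reached.
  It has at least $D_0/2$ columns of length two.
  By \eqref{eq:semigroup}, it suffices to bound $m_\mu(N,a)$ from below.

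  Choose a prime $p$ between $D_0/(10^4a)$ and twice this number.
  Choose $z_1,\dotsc,z_N\in\FF_p$ so that three values occur once, twice and thrice respectively, and every other value occurs $k$ or $k+1$ times.
  Then $k\geq4$ and $k=O(\sqrt{s/a})$.
  Order the $z_i$ so that any three cyclically consecutive ones are distinct.
  This is possible because $9(k+1)<N$, so that any clash can be removed by a transposition.

  Slots with equal values form a \emph{class}.
  Let $H\subset S_N$ be the subgroup preserving each class.
  A projective transformation that preserves the multiset of points $(1,z_i)$ fixes three points, so is trivial.
  Thus the polynomial $\phi$ of Lemma~\ref{lemma:frame} is non-zero at exactly those rearrangements which come from $H$.
  It uses $N(2p+1)\leq D_0/2$ columns of length two, and has degree at most $a/100$ in each slot.

  Divide the classes into three families $A_0,A_1,A_2$, each containing between $20a$ and $40a$ slots.
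  Consider compositions $\gamma$ of $s$, supported on $A_1\cup A_2$, whose entries are at most $s/a$ and are distinct within each class of $A_1\cup A_2$.
  On $A_1$ we may choose any such entries in $[0,s/(80a)]$, and then complete $\gamma$ on $A_2$.
  So these compositions form at least
  \begin{displaymath}
    \Big(\frac s{80a(k+1)}\Big)^{20a}\geq(s/a)^{6a}
  \end{displaymath}
  orbits under $H$, and all the orbits are free.
  By \eqref{eq:dom}, $K_{\nu\gamma}\geq K^*$.

  Take one $\gamma$ from each orbit, and a semistandard tableau of shape $\nu$ and weight $\gamma$.
  On top of each of its columns put two slots from different classes of $A_0$, using the slots of $A_0$ evenly.
  Multiply the resulting minors by $\phi$.
  Each slot still lacks between $a/2$ and $a$ of its degree.
  Supply this with the remaining columns of $\mu$, which have length one or two, never pairing two slots of one class.
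  (List the missing entries class by class, and pair entries that are half the list apart.)
  We obtain $F\in R_{\mu,(a^N)}$ with integer coefficients.

  Evaluate $\sum_{w\in S_N}wF$ modulo $p$ at $v_i=(1,z_i,\xi_i)$, where $\xi_i=0$ on $A_0$ and $\xi_i$ is a vector of indeterminates elsewhere.
  The result is a non-zero multiple of $\sum_{w\in H}w\Phi$, where $\Phi$ is the product of minors of $\xi$ given by the tableau.
  Its component of multidegree $\gamma$ is a non-zero multiple of $\Phi$.
  So all these invariants are linearly independent modulo $p$, and hence over $K$.
  Thus $m_\mu(N,a)\geq(s/a)^{6a}K^*$, which exceeds \eqref{eq:upper}.
\end{proof}

\subsection{Free Weight Spaces}
In this subsection, $20000a\leq N\leq a^{1.001}$, and $p$ is a prime between $N^{0.6}$ and $2N^{0.6}$.
A weight is \emph{balanced} if its entries differ by at most one.
\begin{definition}
  The space $R_{\tau,\omega}$ is \emph{free} if it contains elements $y_1,\dotsc,y_{N!}$ such that the matrix of polynomials $(wy_i)_{i,\,w\in S_N}$ is non-singular.
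\end{definition}
\begin{theorem}
  \label{theorem:free}
  Let $3\leq c\leq a$.
  Suppose that the columns of $\mu$ with lengths in $[c,2c)$ contain at least $a^{1.979}$ boxes.
  Then some of them form a partition $\tau$ with $|\tau|\leq a^{1.96}$, such that $R_{\tau,\omega}$ is free for a balanced weight $\omega$.
\end{theorem}
We first find configurations without symmetry.
\begin{lemma}
  \label{lemma:rigid}
  Let $3\leq r\leq2a^{0.1}$ and $100r^2\leq k\leq N$.
  There is a framed sequence of $k$ distinct points of $\mathbf P^{r-1}(\FF_p)$, at most half of them on any hyperplane, whose underlying set has no non-trivial projective symmetry.
  This set can be chosen projectively inequivalent to any $N$ given sets.
\end{lemma}
\begin{proof}
  Choose the points independently and uniformly.
  The space has $Q\geq p^{r-1}$ points, and $k/Q\leq p^{8/3-r}$.
  The sequence is framed and has distinct terms provided that each new point avoids at most $k$ points and $r(r+1)$ hyperplanes.
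  This has probability at least $2^{-k}$.

  Some hyperplane contains half of the points with probability at most $p^r2^kp^{-k/2}$.
  The set is equivalent to one of the given sets with probability at most $Np^{r^2}(k/Q)^k$.
  A non-trivial symmetry fixes no frame, so it moves at least $k/(r+1)$ points.
  At least $k/(2r+2)$ points are then determined by the symmetry, the other points, and the indices of their preimages.
  This has probability at most $p^{r^2}2^k(k/Q)^{k/(2r+2)}\leq p^{r^2}2^kp^{-k/24}$.
  These three bounds add up to less than $2^{-k}$.
\end{proof}
\begin{proof}
  [Proof of Theorem~\ref{theorem:free}]
  We find $\tau$, a balanced $\omega$, and a point $v$ in characteristic $p$, with the following property.
  For each rearrangement $\omega'$ of $\omega$, some integral $y\in R_{\tau,\omega'}$ is non-zero at $v$ and vanishes at all other rearrangements of $v$.
  Suitable translates of these elements lie in $R_{\tau,\omega}$, and their matrix is diagonal and non-singular at $v$.
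  This proves freeness.

  Suppose first that $c\leq a^{0.1}$.
  Some length $r\in[c,2c)$ occurs for at least $a^{1.75}$ columns.
  Take $v$ from Lemma~\ref{lemma:rigid} with $k=N$, and $y$ from Lemma~\ref{lemma:frame}.
  This uses at most $2prN\leq a^{1.75}$ columns, and its weight is constant.

  Now let $c>a^{0.1}$.
  Divide the slots into $16c$ groups, each of size $k$ or $k+1$.
  Then $900\leq k\leq a^{0.901}$.
  By Lemma~\ref{lemma:rigid} with $r=3$, attach to the groups pairwise inequivalent plane configurations $(z_i)$.
  For $i$ in the group $g$, let $v_i=B_gz_i$, where the $B_g$ are $a\times3$ matrices of independent indeterminates over $\FF_p$.
  Call a set $I$ of slots \emph{independent} if its points $z_i$ in each group are linearly independent.
  For $|I|\leq a$, this is equivalent to $\Delta_I(v)\neq0$.
  We construct $y$ as a product of three factors.

  \emph{The first factor preserves the groups.}
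  Form a random independent set by choosing each slot with probability $1/(100k)$, and discarding the choices in every group where they are dependent.
  Let $S$ be a set of $k$ or $k+1$ slots which meets more than one group.
  It has at least a constant times $k^3$ independent subsets of size four.
  To see this, choose two slots in different groups, then any third, and then a fourth.
  The last choice excludes at most $(k+1)/2+1$ slots, by the condition on lines.
  Each of these subsets is exactly the set chosen from $S$ and from the groups that it meets, with probability at least $\frac12(100k)^{-4}$.
  These events are disjoint.
  So the random set contains four slots of $S$ with probability at least a constant times $1/k$.

  Take $\lceil k^2\log^2a\rceil$ such random sets.
  There are at most $2N^{k+1}$ sets $S$, so with probability tending to $1$, each $S$ has four slots in one of the random sets.
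  By Chernoff's bound, we may also assume that each random set has at most $c$ slots, and that each slot lies in at most $k\log^2a$ of them.
  Assign a column of $\mu$ to each set.
  Complete the set to the length of this column with slots from distinct further groups, and multiply the minors.
  Four vectors of one group are dependent.
  So the product vanishes at every rearrangement of $v$ that does not send groups to groups.

  \emph{The second factor fixes each slot.}
  Let $\phi_g$ be the polynomial of Lemma~\ref{lemma:frame} for the group $g$.
  Divide the groups into $60$ batches of at most $c/3$ groups.
  For each batch, expand $\prod_g\phi_g$.
  In each term, merge the $j$th determinants of the various $\phi_g$ into a single minor.
  Complete it to the length of an assigned column, with slots from distinct groups outside the batch, using the same slots in all terms.
  At a rearrangement of $v$ that sends groups to groups, this minor is the product of the merged determinants and a non-zero constant independent of the term.
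  By Lemmas~\ref{lemma:frame} and~\ref{lemma:rigid}, the first two factors together are non-zero only at $v$ itself.

  In the completions, at least half of the slots are available at each step, and we always take one of least current degree.
  We have used $O(k^2\log^2a+kp)$ columns.
  So every slot has degree $O(k\log^2a+p)\leq a^{0.92}$.

  \emph{The third factor balances the weight.}
  Take further columns until the total number of boxes first exceeds $Na^{0.94}$.
  This defines $\tau$.
  For any balanced $\omega'$ of size $|\tau|$, the missing degrees of the slots are $(1+o(1))a^{0.94}$.
  If their sum is $E$, each group is missing at most $E/(2c)$.
  The further columns have length less than $2c$.
  By the Gale--Ryser theorem, they can be filled so as to supply the missing degrees, with at most one slot from each group in each column.
  These minors are non-zero at $v$.
\end{proof}

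\subsection{Many Boxes Below the Second Row}
\begin{theorem}
  \label{theorem:large}
  If $20000a\leq b\leq a^2$ and $s\geq a^{1.98}$, then $m_\lambda(b,a)\geq\dim W_\lambda(K^a)\geq m_\lambda(a,b)$.
\end{theorem}
This will be deduced from an estimate for smaller $b$.
\begin{lemma}
  \label{lemma:count}
  Let $20000a\leq N\leq a^{1.001}$.
  Let $\mu\vdash aN$ have at most $a$ parts, and at least $a^{1.98}$ boxes below its second row.
  There is a partition $\mu^*$, obtained from $\mu$ by deleting columns with at most $a^{1.96}$ boxes in all, such that
  \begin{displaymath}
    m_\mu(N,a)\geq\Theta^{N/8}\dim W_\mu(K^a),\quad\text{where }\Theta=\prod_i(1+\mu_i^*/N).
  \end{displaymath}
\end{lemma}
\begin{proof}
  The hypothesis of Theorem~\ref{theorem:free} holds for some $c=3\cdot2^j$.
  Take $\tau$, $\omega$ and $y_1,\dotsc,y_{N!}$ from that theorem, and let $\mu^*=\mu-\tau$.
  By freeness, the map $F\mapsto(\sum_ww(y_iF))_i$ is injective on $R_{\mu^*,(a^N)-\omega}$.
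  This weight is balanced, so its weight space is the largest of at most $(3a)^N$.
  Hence
  \begin{displaymath}
    m_\mu(N,a)\geq\frac{\dim W_{\mu^*}(K^N)}{(3aN)^N}.
  \end{displaymath}
  By the hook-content formula,
  \begin{displaymath}
    \frac{\dim W_{\mu^*}(K^N)}{\dim W_{\mu^*}(K^a)}\geq\prod_i\prod_{j=1}^{\mu_i^*}\frac{N+j}{a+j}=\prod_i\prod_{l=a+1}^N\frac{l+\mu_i^*}l\geq\Theta^{N-a}.
  \end{displaymath}
  We have $c\mu_c^*\geq a^{1.975}$.
  Since $(1+x/c)^c$ increases with $c$, it follows that $\Theta\geq(a^{0.974}/c')^{c'}$ for $0<c'\leq c$.
  Taking $c'=3$ gives $3aN\leq\Theta^{0.7}$, so $m_\mu(N,a)\geq\Theta^{N/4}\dim W_{\mu^*}(K^a)$.
  Taking $c'=\min(c,a^{0.96})$ gives $\Theta\geq a^{c'/100}$.
  As $\tau$ has fewer than $2c$ rows,
  \begin{displaymath}
    \dim W_\tau(K^a)\leq\min(a^{4ac},a^{|\tau|})\leq a^{4ac'}\leq\Theta^{N/8}.
  \end{displaymath}
  The lemma follows, because $W_\mu\subset W_{\mu^*}\otimes W_\tau$.
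\end{proof}
\begin{proof}
  [Proof of Theorem~\ref{theorem:large}]
  Let $N_0=\lceil a\log^2a\rceil$, and call a column long if its length is at least three.
  Starting from $\lambda$, remove columns as follows while more than $10aN_0$ boxes remain.
  If possible, subtract $(a)$ or $(2a,2a)$.
  Otherwise take long columns, shortest first, until they contain at least $aN_0+a^2$ boxes.
  Among any $a$ integers, some non-empty subset has sum divisible by $a$.
  So after returning fewer than $a$ of these columns, we have a partition of $aN'$ with $N_0\leq N'\leq2N_0$, which we subtract.
  Its multiplicity is positive by Lemma~\ref{lemma:count}.

  We arrive at $\lambda=\mu+\kappa$, where $\mu\vdash aN$ satisfies the hypotheses of Lemma~\ref{lemma:count}.
  By \eqref{eq:semigroup}, $m_\lambda(b,a)\geq\Theta^{N/8}\dim W_\mu(K^a)$.
  Since $W_\lambda\subset W_\mu\otimes W_\kappa$, it remains to check that $\dim W_\kappa(K^a)\leq\Theta^{N/8}$.

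  Suppose that $\kappa$ has $j\geq1$ rows.
  Then $N\geq8N_0$ and $\dim W_\kappa(K^a)\leq a^{4aj}$, so it suffices to show that $\Theta\geq1.6^j$.
  For $j\leq2$ this follows from $3aN\leq\Theta^{0.7}$.
  If $j\geq3$, the longest columns of $\lambda$, with at least $7aN_0$ boxes, were never touched, and they have length at least $j$.
  So $\mu_j^*\geq0.6N$, and again $\Theta\geq1.6^j$.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:proof}
Fix $C_0$, and then $a_0$, so that Sections~\ref{sec:power} and~\ref{sec:rigid} apply for $a\geq a_0$.
Let
\begin{displaymath}
  C=\max(a_0,\,2C_0,\,20000),
\end{displaymath}
and let $b\geq Ca$.
If $b\geq a^2$, then Theorem~\ref{theorem:quadratic} gives \eqref{eq:foulkes}.
So assume that $b<a^2$, which forces $a>a_0$.

If $s\leq b-a+2$, apply Theorem~\ref{theorem:howe}.
Otherwise $s\geq b/2\geq C_0a$, and $\lambda_3\geq2$ because $\lambda$ has at most $a$ parts.
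Four cases remain.
\begin{enumerate}
\item If $D\leq a^{1.99}$, apply Theorem~\ref{theorem:small} and Lemma~\ref{lemma:bounds}.
\item If $D>a^{1.99}$ and $s/a\leq(a^2/D)^2$, apply Theorem~\ref{theorem:middle} and Lemma~\ref{lemma:bounds}.
\item If $D>a^{1.99}$, $s/a>(a^2/D)^2$ and $s\leq a^{1.98}$, apply Theorem~\ref{theorem:tworows}.
\item If $s>a^{1.98}$, apply Theorem~\ref{theorem:large}.
\end{enumerate}
In each case $m_\lambda(a,b)\leq m_\lambda(b,a)$.
This proves Theorem~\ref{theorem:main}.\qed

\begin{thebibliography}{99}
\bibitem{afprw} M.~Aprodu, G.~Farkas, \c S.~Papadima, C.~Raicu and J.~Weyman, \emph{Koszul modules and Green's conjecture}, Invent. Math. \textbf{218} (2019), 657--720.
\bibitem{bp} C.~Bowman and R.~Paget, \emph{The partition algebra and the plethysm coefficients I: stability and Foulkes' conjecture}, arXiv:1809.08128.
\bibitem{brion} M.~Brion, \emph{Stable properties of plethysm: on two conjectures of Foulkes}, Manuscripta Math. \textbf{80} (1993), 347--371.
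\bibitem{cim} M.-W.~Cheung, C.~Ikenmeyer and S.~Mkrtchyan, \emph{Symmetrizing tableaux and the 5th case of the Foulkes conjecture}, arXiv:1509.03944.
\bibitem{ds} S.~C.~Dent and J.~Siemons, \emph{On a conjecture of Foulkes}, J. Algebra \textbf{226} (2000), 236--249.
\bibitem{foulkes} H.~O.~Foulkes, \emph{Concomitants of the quintic and sextic up to degree four in the coefficients of the ground form}, J. London Math. Soc. \textbf{25} (1950), 205--209.
\bibitem{fulton} W.~Fulton, \emph{Young Tableaux}, Cambridge University Press, 1997.
\bibitem{gay} D.~A.~Gay, \emph{Characters of the Weyl group of $SU(n)$ on zero weight spaces and centralizers of permutation representations}, Rocky Mountain J. Math. \textbf{6} (1976), no.~3.
\bibitem{harman} N.~Harman, \emph{Representations of monomial matrices and restriction from $GL_n$ to $S_n$}, arXiv:1804.04702.
\bibitem{howe} R.~Howe, \emph{$(GL_n,GL_m)$-duality and symmetric plethysm}, Proc. Indian Acad. Sci. Math. Sci. \textbf{97} (1987), 85--109.
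\bibitem{ik} C.~Ikenmeyer and U.~Kandasamy, \emph{Implementing geometric complexity theory: on the separation of orbit closures via symmetries}, Proc. 52nd ACM Symposium on Theory of Computing, 2020.
\bibitem{jp} G.~D.~James and M.~H.~Peel, \emph{Specht series for skew representations of symmetric groups}, J. Algebra \textbf{56} (1979), 343--364.
\bibitem{macdonald} I.~G.~Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.
\bibitem{manivel} L.~Manivel, \emph{Gaussian maps and plethysm}, Lecture Notes in Pure and Appl. Math. \textbf{200}, Dekker, 1998, 91--117.
\bibitem{mckay} T.~McKay, \emph{On plethysm conjectures of Stanley and Foulkes}, J. Algebra \textbf{319} (2008), 2050--2071.
\bibitem{mn} J.~M\"uller and M.~Neunh\"offer, \emph{Some computations regarding Foulkes' conjecture}, Experiment. Math. \textbf{14} (2005), 277--283.
\bibitem{npps} S.~P.~Narayanan, D.~Paul, A.~Prasad and S.~Srivastava, \emph{Character polynomials and the restriction problem}, Algebr. Comb. \textbf{4} (2021), 703--722.
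\bibitem{oai6} OpenAI, \emph{Foulkes' conjecture for the sixth symmetric power}, preprint, September 2026, \url{https://github.com/openai/math}.
\bibitem{oaiq} OpenAI, \emph{Quadratic stabilization of the canonical Foulkes--Howe map}, preprint, September 2026, \url{https://github.com/openai/math}.
\bibitem{rsw} C.~Raicu, S.~V~Sam and J.~Weyman, \emph{On some modules supported in the Chow variety}, arXiv:2108.10910.
\bibitem{thrall} R.~M.~Thrall, \emph{On symmetrized Kronecker powers and the structure of the free Lie ring}, Amer. J. Math. \textbf{64} (1942), 371--388.
\end{thebibliography}
\end{document}
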